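\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Questions}[Theorem]{Questions}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Del Pezzo surfaces over local fields]{Isogenies of Del Pezzo Surfaces of Degree One and Unirationality over Local Fields}
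\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study dominant rational maps between del Pezzo surfaces of degree one with good reduction over a local field whose residue field is larger than an absolute constant.

We prove an isogeny theorem: in residue characteristic at least $7$, two such surfaces with the same Galois action on their $E_8$-lattices dominate each other by separable maps. This holds in equal and in mixed characteristic.

We deduce that over $\FF_q((t))$, with $q$ odd and large, every del Pezzo surface of degree one with good reduction is unirational. In particular, a del Pezzo surface of degree one over a global field of odd characteristic is unirational over all but finitely many completions.

Finally, over $p$-adic fields we reduce the same statement to finding one unirational surface for each of nine conjugacy classes in $W(E_8)$. We do not construct these nine surfaces.
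\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Unirationality of del Pezzo surfaces}
It is an old problem, going back to Segre and Manin, whether a del Pezzo surface with a rational point is unirational over its ground field. In degree at least $2$, one sufficiently general point is enough \cite{Manin, STVA}. Over a local field, a smooth variety with a rational point has a Zariski dense set of them, so there the answer is positive in these degrees. It is also positive for conic bundles over $p$-adic fields, by Yanchevski\u{\i} \cite{Yanchevskii}, see also \cite{Kollar}.

A del Pezzo surface of degree one always has a rational point, namely the base point of the anticanonical pencil. If it carries a conic bundle and the characteristic is not $2$, then it is unirational by Koll\'ar and Mella \cite{KM}. The main remaining case is that of Picard rank one.

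\subsection{The Jacobian construction}
Unirational surfaces of degree one and Picard rank one were recently constructed by Cheltsov, Loginov, Orlov, and Prokhorov \cite{CLOP}, see also \cite{Massarenti}. They start from a unirational surface with a genus one fibration, pass to the Jacobian, and contract the zero section. They also show that not every surface arises from their construction. This suggests the following questions.

\begin{Questions}\label{questions}
Let $S$ be a del Pezzo surface of degree one over a non-archimedean local field $K$.
\begin{enumerate}
\item Is $S$ unirational over $K$?
\item Does the answer depend only on the Galois action on the geometric Picard group?
\end{enumerate}
\end{Questions}

We address both questions for surfaces with good reduction and large residue field.

\subsection{The isogeny theorem}
Let $S$ be a del Pezzo surface of degree one over a field $k$. The Galois action on $K_S^\perp\subset\Pic(S_{k^s})$ is a homomorphism $\rho\colon\Gal(k^s/k)\to W(E_8)$, well defined up to conjugation. We call it the \emph{type} of $S$. Over a finite field, a type is a conjugacy class in $W(E_8)$. A field is \emph{PAC} if every geometrically integral variety over it has a rational point.

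\begin{Theorem}[Section \ref{sec: isogeny theorem}]\label{thm: isogeny}
There is an absolute constant $q_0$ with the following property. Let $O$ be a henselian local domain with fraction field $K$ and residue field $\kappa$ of characteristic different from $2$. Assume that $\kappa$ is PAC, or finite with at least $q_0$ elements.

Let $S$ and $S'$ be del Pezzo surfaces of degree one over $K$ with good reduction over $O$, whose reductions have the same type. If $\kappa$ has characteristic $3$ or $5$, assume that the anticanonical pencil of the reduction of $S'$ has non-constant $j$-invariant. Then, there is a dominant and separable rational map $S'\dashrightarrow S$ over $K$.
\end{Theorem}

The map is a composite of maps of degree $4$, each attached to a $2$-isogeny between anticanonical curves. We show that the chains of such isogenies from $S'$ to $S$ include a smooth family that is geometrically irreducible over $\kappa$. The main geometric input is that the universal vector extension of an elliptic curve does not split (Lemma \ref{lem: tangent}).

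\subsection{Local fields of positive characteristic}
By Theorem \ref{thm: isogeny}, it is enough to find one unirational surface of each type. We can do so in odd characteristic.

\begin{Theorem}[Theorem \ref{thm: unirational general}]\label{thm: unirational}
There is an absolute constant $q_1$ such that, for all odd prime powers $q\geq q_1$, every del Pezzo surface of degree one with good reduction over $\FF_q((t))$ is unirational over $\FF_q((t))$.
\end{Theorem}

A surface over a global field has good reduction at almost all places, and only finitely many places have a small residue field. This gives the following statement, which has no hypothesis on the surface or on the size of the constant field.

\begin{Corollary}
A del Pezzo surface of degree one over a global field $K$ of odd characteristic is unirational over $K_v$ for all but finitely many places $v$.
\end{Corollary}

Theorem \ref{thm: unirational} is not obtained by lifting a parametrisation of the special fibre. Our parametrisations involve multiplication by $p$ on elliptic curves, so they are inseparable, and we have no control over their deformations. What we lift is a chain of isogenies that joins $S$ to a constant surface.

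\subsection{$p$-adic fields}
In mixed characteristic, we obtain a reduction to finitely many cases.

\begin{Theorem}[Section \ref{sec: padic}]\label{thm: padic}
Let $K$ be a finite extension of $\QQ_p$, $p\geq7$, whose residue field has at least $q_0$ elements. For a conjugacy class $w$ in $W(E_8)$, consider the del Pezzo surfaces of degree one over $K$ with good reduction of type $w$. Then, either all of them are unirational or none is. The first alternative holds unless $w$ is one of the nine classes with $\det(1-w)=1$.
\end{Theorem}

We do not know which alternative holds for these nine classes. We also do not treat bad reduction, small residue fields, or residue characteristic $2$, and our proof does not give explicit values for $q_0$ and $q_1$.

\subsection*{Organisation}
In Section \ref{sec: periods}, we recall how a del Pezzo surface of degree one is encoded by its period along an anticanonical curve.

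In Section \ref{sec: torsors}, we turn an isogeny of anticanonical curves into a dominant map of surfaces.

In Section \ref{sec: chains}, we study the varieties of chains of $2$-isogenies, and in Section \ref{sec: isogeny theorem}, we deduce the isogeny theorem.

Sections \ref{sec: positive} and \ref{sec: padic} contain the applications in positive and in mixed characteristic.

\subsection*{Notations and Conventions}
All fields and schemes lie over $\ZZ[1/2]$. We write $k^s$ and $\bar k$ for a separable and an algebraic closure of a field $k$. A del Pezzo surface has \emph{good reduction} over $O$ if it is the generic fibre of a smooth projective $O$-scheme whose fibres are del Pezzo surfaces. Let $I_{1,8}$ be the lattice with orthogonal basis $h,e_1,\dots,e_8$, where $h^2=1$ and $e_i^2=-1$. We set
$$
\omega:=3h-\textstyle\sum e_i,\qquad \Lambda:=\omega^\perp,\qquad W:=\mathrm{O}(\Lambda)=W(E_8),
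$$
so that $I_{1,8}=\ZZ\omega\oplus\Lambda$. A \emph{root} is a vector in $\Lambda$ of square $-2$.

\section{Del Pezzo surfaces and their periods}\label{sec: periods}

In this section, we collect classical material, for which we refer to \cite{Demazure, CD, SS}.

\subsection{The anticanonical pencil}
Let $S$ be a del Pezzo surface of degree one over $k$. Blowing up the base point $o$ of $|-K_S|$ gives an elliptic surface $J(S)\to\PP^1$ with a section. It is geometrically rational and has geometrically integral fibres, and every such elliptic surface arises in this way. Over $\bar k$, restriction to the generic fibre identifies $K_S^\perp\cong\Lambda$ with the Mordell--Weil group.

We call $S$ \emph{isotrivial} if the $j$-invariant of this fibration is constant. The singular fibres are of type $\mathrm{I}_1$ or $\mathrm{II}$, and the characteristic is not $2$. Hence, the poles of $j$ are simple and they correspond to the nodal fibres. In particular, a non-constant $j$ is separable, and being non-isotrivial is an open condition in families.

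\subsection{Markings and periods}
A \emph{marking} of $S$ is an isometry $\varphi\colon\Lambda\to K_S^\perp$. We extend it by $\varphi(\omega)=-K_S$. The $\varphi(e_i)$ are then the classes of eight disjoint $(-1)$-curves, which contract to eight points of $\PP^2$ in general position. Thus, marked surfaces have a fine moduli space $M$, which is open in $(\PP^2)^4$ and on which $W$ acts. The markings of a family form a $W$-torsor over its base.

Let $C\in|-K_S|$ and $E:=\Pic^0_C$. The \emph{period} of $(S,\varphi,C)$ is the homomorphism
$$
\chi\colon\Lambda\to E,\qquad\lambda\mapsto\varphi(\lambda)|_C .
$$
We call a homomorphism $\chi$ \emph{regular} if $\chi(\alpha)$ is nowhere zero for every root $\alpha$. The following Torelli theorem is well known, see for example \cite{Merindol}.

\begin{Proposition}\label{prop: torelli}
Over any base, $(S,\varphi,C)\mapsto(E,\chi)$ is an equivalence between marked surfaces with a smooth anticanonical curve and elliptic curves with a regular homomorphism from $\Lambda$. Over a field, the same holds for anticanonical curves with $E\cong\GG_a$.
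\end{Proposition}

\begin{proof}
We recall the inverse construction. Let $(C,o)$ be the Weierstra\ss{} curve with smooth locus $E$. For $E=\GG_a$, this is $y^2=x^3$. Extend $\chi$ to $\theta\colon I_{1,8}\to\Pic_C$ by $\theta(\omega)=\OO_C(o)$. Write $\theta(e_i)=\OO_C(p_i)$, embed $C$ as a plane cubic by $\theta(h)$, and blow up the $p_i$. Up to sign, the roots are
$$
e_i-e_j,\qquad h-e_i-e_j-e_l,\qquad 2h-e_{i_1}-\dots-e_{i_6},\qquad \omega-e_i .
$$
The vanishing of $\chi$ on them means, respectively, that two of the points coincide, three lie on a line, six lie on a conic, or all lie on a cubic singular at one of them. Hence, the blow-up is a del Pezzo surface exactly if $\chi$ is regular. The two constructions are mutually inverse and commute with base change.
\end{proof}

\subsection{Twists}
For $\rho\colon\Gal(k^s/k)\to W$ and a quasi-projective $W$-scheme $Z$, we denote by $Z_\rho$ the twist of $Z_k$ by $\rho$. Marked surfaces have no automorphisms. Thus, $M_\rho(k)$ classifies surfaces over $k$ together with a $\rho$-equivariant marking over $k^s$.

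Similarly, let $E$ be an elliptic curve over $k$ or $\GG_a$. By Proposition \ref{prop: torelli} and Galois descent, a regular and $\rho$-equivariant $\chi\colon\Lambda\to E(k^s)$ defines a surface $S(E,\chi)$ of type $\rho$ over $k$, together with an anticanonical curve.

\section{Isogenies and torsors}\label{sec: torsors}

In this section, we show that isogenies of periods come from dominant maps of surfaces. The link is a Halphen surface, viewed as a torsor under its Jacobian \cite[Chapter V]{CD}. The description of the special fibre in Step 3 below is an instance of Raynaud's description of N\'eron models \cite{Raynaud}.

\begin{Proposition}\label{prop: halphen}
Let $E'$ be an elliptic curve over $k$ or $\GG_a$. Let $N\in E'(k)$ have prime order $m$, and let $\psi\colon E'\to E:=E'/\langle N\rangle$ be the quotient map. Let $\chi'\colon\Lambda\to E'(k^s)$ be $\rho$-equivariant and assume that $\chi:=\psi\circ\chi'$ is regular. Set $S':=S(E',\chi')$ and $S:=S(E,\chi)$.

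Let $H\to S'$ be the blow-up of the point $x$ on the given anticanonical curve with $\OO(x-o)=N$. Let $R$ be the exceptional curve and let $F$ be the strict transform of the anticanonical curve. Then, the following hold:
\begin{enumerate}
\item The linear system $|mF|$ defines a relatively minimal fibration $f\colon H\to\PP^1$ with smooth generic fibre of genus one. All fibres other than $mF$ are geometrically integral, and $R$ has degree $m$ over $\PP^1$.
\item The Jacobian of $f$ is isomorphic to $J(S)$ over $k$, and $mF$ corresponds to the given anticanonical curve of $S$.
\item The rule $y\mapsto\OO(my-R)$ on the generic fibre defines a dominant rational map $S'\dashrightarrow S$ of degree $m^2$. It is separable if $m$ is invertible in $k$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Note that $\chi'$ is regular because $\chi$ is.

\emph{Step 1: the fibration.} We have $F=-K_H$, $F^2=0$, and $\OO_F(-F)=N$. Thus, $\OO_F(iF)$ has no cohomology if $m\nmid i$, and it is trivial for $i=m$. By induction, $h^0(iF)=1$ and $h^1(iF)=0$ for $0\leq i<m$, and $|mF|$ is a pencil without base points. It defines a relatively minimal fibration of arithmetic genus one, and $R\cdot mF=m$.

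Over $\bar k$, we have $F^\perp=\Lambda\oplus\ZZ F$. Let $D\sim\lambda+nF$ be a component of a fibre other than $mF$. It is disjoint from $F$, so $\chi'(\lambda)=nN$ and $\chi(\lambda)=0$. Hence, $\lambda$ is not a root. By adjunction, this forces $D^2=0$ and $\lambda=0$. Then, $h^0(nF)\geq2$, so $n\geq m$ and $D$ is the whole fibre.

Let $\mathsf{E}$ be the Jacobian of the generic fibre. By Tsen's theorem,
\begin{equation}\label{eq: MW}
\mathsf{E}(\bar k(t))\,\cong\,F^\perp/\ZZ F\,\cong\,\Lambda .
\end{equation}
This is not a torsion group, so $f$ is not quasi-elliptic. This proves (1).

\emph{Step 2: the Jacobian is rational.} By the Leray spectral sequence, the rank one sheaf $R^1f_*\OO_H$ has no cohomology, so it is $\OO(-1)$. In particular, $f$ is cohomologically flat. Hence, $\mathcal{P}:=\Pic^0_{H/\PP^1}$ is a smooth algebraic group space with Lie algebra $\OO(-1)$, see \cite[Sections 8.3 and 8.4]{BLR}.

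Let $J$ be the minimal Weierstra\ss{} model of $\mathsf{E}$ over $\PP^1_k$. Its smooth locus $\mathcal{J}$ over $\PP^1_k$ is the identity component of the N\'eron model \cite[Section 1.5]{BLR}. Write $\Lie\mathcal{J}=\OO(-c)$. The N\'eron mapping property, applied to an \'etale atlas of $\mathcal{P}$, gives a homomorphism $\nu\colon\mathcal{P}\to\mathcal{J}$ that is generically an isomorphism. Therefore, $c\leq1$.

The corresponding integer $\bar c$ of the minimal model over $\bar k$ satisfies $0\leq\bar c\leq c$. If $\bar c=0$, then $\mathsf{E}$ is constant over $\bar k(t)$, contradicting \eqref{eq: MW}. Thus, $\bar c=c=1$, so $J_{\bar k}$ is minimal and rational. By \eqref{eq: MW} and the Shioda--Tate formula, $J$ is smooth. Hence, $J=J(S_1)$ for a del Pezzo surface $S_1$ of degree one. Moreover, $\Lie\nu$ is an isomorphism, so $\nu$ is \'etale.

\emph{Step 3: the special fibre.} Say that $mF$ lies over $0$. Since $\OO_F(-iF)$ has no cohomology for $0<i<m$, restriction to $F$ is an isomorphism $\mathcal{P}_0\cong E'$. The kernel of $\nu$ is \'etale over $\PP^1$. Thus, a $\bar k$-point of $\ker\nu_0$ extends to a section of $\ker\nu$ over the henselisation of $\PP^1_{\bar k}$ at $0$. Such sections are the line bundles that are trivial on the generic fibre, that is, the powers of $\OO(F)$. Hence, $\ker\nu_0=\langle N\rangle$, and $\nu_0$ induces a $k$-isomorphism $E\cong\mathcal{J}_0$.

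\emph{Step 4: the period.} By \eqref{eq: MW}, we have a Galois-equivariant isomorphism $\varphi\colon\Lambda\to K_{S_1}^\perp$. To see that it is an isometry, choose a finite cover of $\PP^1_{\bar k}$ over which $f$ has a section. Then, choose a smooth projective model $X$ of the base change that maps to both $H$ and $J$. These two maps have the same degree. The pullbacks $a$ of $\lambda$ and $b$ of $\varphi(\lambda)$ to $X$ are orthogonal to all vertical curves, and $a-b$ is vertical. Hence, $a^2-b^2=(a-b)(a+b)=0$.

The section of $\mathcal{J}$ attached to $\varphi(\lambda)$ is $\nu(\lambda)$, and its value at $0$ is $\psi(\chi'(\lambda))$. Thus, the period of $(S_1,\varphi,J_0)$ is $\chi$, and $S_1\cong S$ by Proposition \ref{prop: torelli}. This proves (2). The map in (3) is a twisted form of multiplication by $m$ on $\mathsf{E}$, which proves (3).
\end{proof}

\section{Chains of isogenies}\label{sec: chains}

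In this section, we iterate the case $m=2$ of Proposition \ref{prop: halphen}. A new anticanonical curve may be chosen after each step, so that every step contributes one parameter.

\subsection{The varieties of chains}
Let $A$ be the moduli space of pairs $(E,\chi)$, where $E$ is an elliptic curve and $\chi$ is regular. By Proposition \ref{prop: torelli}, it is open in a $\PP^1$-bundle over $M$. We denote the smooth and surjective projection by $\pi\colon A\to M$.

Let $B$ be the moduli space of triples $(E',N,\chi')$, where $N\in E'$ has order $2$ and the composite $\chi$ of $\chi'$ with $E'\to E'/\langle N\rangle$ is regular. The map $B\to A$ given by $(E',\chi')$ is \'etale, and the one given by $(E'/\langle N\rangle,\chi)$ is finite \'etale of degree $3\cdot2^8$. Composing them with $\pi$, we obtain smooth $W$-equivariant morphisms
$$
u\colon B\to M\qquad\text{and}\qquad l\colon B\to M,
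$$
which record the upper surface $S'$ and the lower surface $S$.

\begin{Lemma}\label{lem: one step}
The geometric fibres of $u$ and $l$ are irreducible curves.
\end{Lemma}

\begin{proof}
Fix a marked surface over an algebraically closed field $k$. Let $\mathsf{E}\colon y^2=g(x)$ be its generic anticanonical curve, so that $\mathsf{E}(k(t))=\Lambda$. This group is torsion-free, so the cubic $g$ is irreducible. Let $L:=k(t)(e)$, where $g(e)=0$.

The fibre of $u$ is open in the irreducible curve of points of order $2$. It contains the generic point, because no root is a torsion section.

The fibre of $l$ is finite \'etale over an open subset of the $t$-line, so it suffices to show that its generic fibre is connected. The $2$-isogenies $\psi$ with target $\mathsf{E}$ correspond to the zeros of $g$. For the one corresponding to $e$ and a section $P\neq0$, the fibre $\psi^{-1}(P)$ is obtained by adjoining $\sqrt{x(P)-e}$ to $L$. By classical $2$-descent \cite[Chapters 14 and 15]{Cassels}, the map $P\mapsto x(P)-e$ embeds $\Lambda/2\Lambda$ into $L^\times/L^{\times2}$. Hence, lifting a basis of $\Lambda$ gives a field extension of $L$ of degree $2^8$.
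\end{proof}

\begin{Definition}
The scheme of \emph{chains} of length $n$ is
$$
Z_n\,:=\,\{(b_1,\dots,b_n)\in B^n\mid u(b_i)=l(b_{i+1})\}.
$$
We write $l,u\colon Z_n\to M$ for $l(b_1)$ and $u(b_n)$, and we set $Z_n(x):=l^{-1}(x)$.
\end{Definition}

By Lemma \ref{lem: one step}, both $l$ and $u$ are smooth on $Z_n$, with geometrically irreducible fibres.

\subsection{Division by powers of two}
For the rest of this section, we work over an algebraically closed field $k$.

Let $A_r\subset A$ be the open subset where $2^r\chi$ is regular, and let $m_r\colon A_r\to A$ be the finite \'etale map $(E,\chi)\mapsto(E,2^r\chi)$. Let $\widetilde{A}_r\to A_r$ be the finite \'etale cover given by choosing a point $N\in E$ of order $2$. Alternating the isogeny $E\to E/\langle N\rangle$ with its dual, we obtain a morphism
\begin{equation}\label{eq: sigma}
\sigma_r\colon\widetilde{A}_r\to Z_{2r}\qquad\text{with}\qquad u\circ\sigma_r=\pi,\quad l\circ\sigma_r=\pi\circ m_r .
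\end{equation}

\begin{Lemma}\label{lem: cosets}
Let $G$ be a commutative algebraic group, and let $Y\subset G$ be a closed subset that contains a coset of $G[2^r]$ for every $r$. Then, $Y$ contains a coset of the Zariski closure of $\bigcup_r G[2^r]$.
\end{Lemma}

\begin{proof}
The sets $\{g\mid g+G[2^r]\subset Y\}$ are closed, non-empty, and decreasing, so they have a common point.
\end{proof}

\begin{Lemma}\label{lem: division}
Let $E$ be an elliptic curve and let $\chi\in\Hom(\Lambda,E)$ be arbitrary. Then, there are $r$ and a regular $\chi'$ with $2^r\chi'=\chi$, such that $S(E,\chi')$ is not isotrivial.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem: cosets}, the $2$-power division points of $\chi$ are dense in $\Hom(\Lambda,E)$. The two conditions on $\chi'$ are open, so it suffices to satisfy them at one point. Embed $E$ as a plane cubic. Reducible cubics have codimension $2$. Thus, a general pencil through $E$ has only integral members, nine distinct base points, and non-constant $j$-invariant. Blowing up eight of the base points gives such a point.
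\end{proof}

For $a=(E,\chi)\in A(k)$, let $\ell_a\subset T_aA$ be the tangent line to the fibre of $\pi$. We call $a$ \emph{transverse} if a generator of $\ell_a$ induces a non-trivial deformation of $E$. If a surface is not isotrivial, then all but finitely many points above it are transverse, since $j$ is separable. If it is isotrivial, then none is, since an isotrivial family of elliptic curves over a smooth curve is \'etale locally constant.

The next lemma is the heart of the argument. It says that the directions $\ell_{a'}$ at the division points of $a$ span $T_aA$.

\begin{Lemma}\label{lem: tangent}
Let $a\in A(k)$ be transverse and let $\Xi\subset T_aA$ be a hyperplane containing $\ell_a$. Then, there are $r$ and a transverse point $a'\in m_r^{-1}(a)$ with $dm_r(\ell_{a'})\not\subset\Xi$.
\end{Lemma}

\begin{proof}
Write $a=(E,\chi)$ and fix a non-trivial deformation $\mathcal{E}$ of $E$ over $k[\varepsilon]$. Its Weil restriction $E^\natural$ to $k$ is an extension of $E$ by $\Lie E\cong\GG_a$. This extension does not split, since a section would trivialise $\mathcal{E}$. Applying $\Hom(\Lambda,-)$, we obtain
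$$
0\,\to\,V\,\to\,P^\natural\,\to\,P\,\to\,0,\qquad P=\Hom(\Lambda,E)\cong E^8 .
$$
For regular $\chi'\in P$, the fibre of $P^\natural$ over $\chi'$ is the affine hyperplane in $T_{(E,\chi')}A$ of vectors inducing the deformation $\mathcal{E}$. Its direction is $V$. On these affine hyperplanes, $dm_r$ is multiplication by $2^r$ in $P^\natural$.

Let $P^\circ\subset P$ be the open set of transverse points, which contains $\chi$. For $\chi'\in P^\circ$, the line $\ell_{(E,\chi')}$ meets the affine hyperplane in a single point $v(\chi')$. This defines a section $v\colon P^\circ\to P^\natural$.

Since $v(\chi)\in\Xi$, the intersection $V':=\Xi\cap V$ is a hyperplane in $V$. Thus, $G:=P^\natural/V'$ is an extension of $P$ by $\GG_a$. It does not split: one of the eight factors $\Lie E$ of $V$ is not contained in $V'$, and the restriction of $G$ to the corresponding factor $E$ of $P$ is $E^\natural$. Let $\bar v\colon P^\circ\to G$ be induced by $v$, and let $\Gamma$ be the closure of its image. Then, $\Gamma\to P$ is birational.

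Suppose that the lemma is false. Then, $2^r\bar v(\chi')=\bar v(\chi)$ whenever $\chi'\in P^\circ$ and $2^r\chi'=\chi$. Multiplication by $2$ is bijective on $\GG_a$, so the solutions of $2^rg=\bar v(\chi)$ in $G$ map bijectively to the solutions of $2^r\chi'=\chi$ in $P$. Hence, these solutions $g$, which form a coset of $G[2^r]$, all lie in the union $Y$ of $\Gamma$ and the preimage of $P\setminus P^\circ$.

The $2$-power torsion of $G$ has dense image in $P$. By Lemma \ref{lem: cosets}, the set $Y$ contains a coset of a smooth connected subgroup $G'\subset G$ that surjects onto $P$. This coset lies in $\Gamma$, and thus equals $\Gamma$ for dimension reasons. Then, $G'\to P$ is a birational homomorphism, hence an isomorphism. This splits $G$, a contradiction.
\end{proof}

\subsection{Smoothness}

\begin{Proposition}\label{prop: smooth}
Let $x\in M(k)$. For $n\gg0$, the morphism $u\colon Z_n(x)\to M$ is smooth on a dense open subset.
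\end{Proposition}

\begin{proof}
By Lemma \ref{lem: division} and \eqref{eq: sigma}, there are chains $z\in Z_n(x)$ such that $u(z)$ is not isotrivial. Among these, with $n$ varying, choose one for which $U:=du(T_zZ_n(x))$ has maximal dimension.

Suppose that $U\neq T_{u(z)}M$. Choose a transverse point $a$ above $u(z)$ and a hyperplane $\Xi\supset d\pi^{-1}(U)$, and let $a'$ be as in Lemma \ref{lem: tangent}. Using $\sigma_r$, we extend chains by a morphism
$$
Z_n(x)\times_M\widetilde{A}_r\,\to\,Z_{n+2r}(x).
$$
At a point above $(z,a')$, the tangent space of the source has image $dm_r^{-1}d\pi^{-1}(U)$ in $T_{a'}A$. This subspace has dimension $\dim U+1$ and does not contain $\ell_{a'}$, so it injects into $T_{\pi(a')}M$. Since $\pi(a')$ is not isotrivial, this contradicts maximality.

Hence, $u$ is smooth at $z$, and thus on a dense open subset of the irreducible variety $Z_n(x)$. This property passes from $n$ to $n+1$, because $Z_{n+1}(x)=Z_n(x)\times_MB$ and $u\colon B\to M$ is smooth.
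\end{proof}

\subsection{Irreducibility}

\begin{Proposition}\label{prop: irreducible}
Let $x\in M(k)$. For $n\gg0$, the generic fibre of $u\colon Z_n(x)\to M$ is geometrically irreducible.
\end{Proposition}

\begin{proof}
Let $n$ be large enough for Proposition \ref{prop: smooth}. The algebraic closure $L_n$ of $k(M)$ in $k(Z_n(x))$ is finite and separable over $k(M)$, and $k(Z_n(x))$ is a regular extension of $L_n$. Let $M_n\to M$ be the normalisation in $L_n$. We have to show that it has degree one for $n\gg0$.

\emph{Step 1: the covers stabilise.} By Lemma \ref{lem: one step}, the pullbacks $l^*M_n$ and $u^*M_{n+1}$ to $B$ are normal and integral. Since $Z_{n+1}(x)=Z_n(x)\times_MB$, the function field of $l^*M_n$ is algebraically closed in that of $Z_{n+1}(x)$. Hence, it contains $L_{n+1}$, and thus the function field of $u^*M_{n+1}$. Therefore, the degrees $[L_n:k(M)]$ do not increase. For $n$ at least some $n_0$ they are constant, and then $l^*M_n\cong u^*M_{n+1}$. By \eqref{eq: sigma}, we obtain
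\begin{equation}\label{eq: stable}
(\pi\circ m_r)^*M_n\,\cong\,\pi^*M_{n+2r}\qquad\text{over }\widetilde{A}_r,\text{ for all }n\geq n_0 .
\end{equation}

\emph{Step 2: they are \'etale.} Let $\Delta_n\subset M$ be the branch locus of $M_n$, which has pure codimension one by purity. By \eqref{eq: stable},
\begin{equation}\label{eq: branch}
m_r^{-1}\pi^{-1}(\Delta_n)\,=\,A_r\cap\pi^{-1}(\Delta_{n+2r}).
\end{equation}
Suppose that $\Delta_n\neq\emptyset$ for some $n\geq n_0$. By Lemma \ref{lem: division} and \eqref{eq: branch}, we may increase $n$ and assume that $\Delta_n$ contains a non-isotrivial surface. Then, there is a transverse point $a$ at which the divisor $\pi^{-1}(\Delta_n)$ is smooth. Let $\Xi$ be its tangent space, which contains $\ell_a$.

By \eqref{eq: branch}, for every $a'\in m_r^{-1}(a)$, the morphism $m_r$ sends the fibre of $\pi|_{A_r}$ through $a'$ into $\pi^{-1}(\Delta_n)$. Hence, $dm_r(\ell_{a'})\subset\Xi$, contradicting Lemma \ref{lem: tangent}. Thus, $M_n\to M$ is \'etale for all $n\geq n_0$.

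\emph{Step 3: they are trivial.} Fix $n\geq n_0$ and set $X:=(\PP^2)^8$. The locus of points in general position is a $\mathrm{PGL}_3$-torsor over $M$, so the pullback of $M_n$ to it is integral. Let $Y\to X$ be the normalisation of $X$ in this pullback.

Let $I$ be the variety of smooth plane cubics together with eight distinct ordered points on them. The cubics through such points form exactly a pencil. Thus, $I\to X$ is smooth, with open image $X'$. If $C$ is a smooth cubic and $c_1,\dots,c_8\in\Pic^0(C)$ are distinct, then $\{(p+c_1,\dots,p+c_8)\mid p\in C\}$ is a complete curve in $X'$. It has positive degree on every factor of $X$, so it meets every divisor. Hence, $X\setminus X'$ has codimension at least $2$.

Over $I$, we have a family of pairs $(E,\chi)$, where $\chi$ need not be regular. Let $I_r\to I$ be the \'etale morphism given by choosing a point of order $2$ and a \emph{regular} $\chi'$ with $2^r\chi'=\chi$. By Lemma \ref{lem: division}, the $I_r$ cover $I$. The period $\chi'$ defines a morphism $I_r\to M$. By \eqref{eq: stable}, the pullbacks of $Y$ and of $M_{n+2r}$ to $I_r$ agree on the dense open subset where $\chi$ is regular. Both are normal and finite over $I_r$, so they agree everywhere.

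By Step 2, it follows that $Y$ is \'etale over $X'$, and by purity it is \'etale over $X$. Since $X$ is simply connected, we conclude that $Y=X$ and $M_n=M$.
\end{proof}

\subsection{Descending chains}
So far, we have fixed the lower end of a chain. For a fixed upper end, a weaker statement is enough.

\begin{Lemma}\label{lem: down}
Let $x'\in M(k)$, and assume that it is not isotrivial if $k$ has characteristic $3$ or $5$. Let $U\subset M$ be open and dense. Then, there is a chain $z$ with $u(z)=x'$ and $l(z)\in U$.
\end{Lemma}

\begin{proof}
Suppose first that $x'$ is isotrivial, so that the characteristic is not $2$, $3$, or $5$. In these characteristics, an isotrivial surface has a fibre of type $\mathrm{II}$, and thus $j=0$. A curve that is $2$-isogenous to one with $j=0$ has $j=2^4\cdot3^3\cdot5^3\neq0$. Hence, one step leads from $x'$ down to a non-isotrivial surface. We may therefore assume that $x'$ is not isotrivial.

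It suffices to find $z$ over an extension of $k$. Let $(E,\chi)$ be the geometric generic point of $\pi^{-1}(x')$ and set $P:=\Hom(\Lambda,E)$. Then, $\chi$ is injective, and $\End(E)=\ZZ$ because $j(E)$ is transcendental. Thus, no non-zero multiple of $\chi$ lies in a proper algebraic subgroup of $P$.

The set $U$ contains a non-isotrivial surface over $k$, and $E$ occurs among its anticanonical curves after extending scalars. Hence, the regular periods whose surface lies in $U$ form a non-empty open subset of $P$. By \eqref{eq: sigma}, it remains to show that the points $2^r\chi$ are dense in $P$.

For this, we use a standard degree argument. The closures of the sets $\{2^i\chi\mid i\geq r\}$ stabilise to a closed set $Y$ with $2Y=Y$. A component $Y_0$ of maximal dimension satisfies $2^sY_0=Y_0$ for some $s\geq1$. Let $\overline{Y}$ be its image in the quotient $\overline{P}$ of $P$ by the reduced stabiliser of $Y_0$, and let $g=\dim\overline{P}$. The preimage of $\overline{Y}$ under $2^s$ contains $2^{2sg}$ distinct translates of $\overline{Y}$. On the other hand, its degree with respect to an ample class is $2^{2s(g-\dim\overline{Y})}\deg\overline{Y}$. Hence, $\overline{Y}$ is a point, and it is torsion since it is fixed by $2^s$. As $Y_0$ contains some $2^i\chi$, we find $\overline{P}=0$ and $Y_0=P$.
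\end{proof}

\section{The isogeny theorem}\label{sec: isogeny theorem}

In this section, we find a chain over the residue field and lift it.

\begin{Proposition}\label{prop: rational chain}
There is a constant $q_0$ with the following property. Let $\kappa$ be PAC, or finite with at least $q_0$ elements. Let $\rho\colon\Gal(\kappa^s/\kappa)\to W$ and $x,x'\in M_\rho(\kappa)$. In characteristic $3$ or $5$, assume that $x'$ is not isotrivial. Then, for some $n$, there is a point $z\in(Z_n)_\rho(\kappa)$ above $(x,x')$ at which $(l,u)\colon Z_n\to M\times M$ is smooth.
\end{Proposition}

\begin{proof}
First, let $\kappa$ be PAC. We twist all schemes by $\rho$ and drop it from the notation. Choose $n$ as in Propositions \ref{prop: smooth} and \ref{prop: irreducible}, and let $Z^\circ\subset Z_n(x)$ be the smooth locus of $u$. There is a dense open $U\subset M$, defined over $\kappa$, over which the fibres of $Z^\circ$ are non-empty and geometrically irreducible. By Lemma \ref{lem: down}, there is an $n'$ such that
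$$
T\,:=\,\{z'\in Z_{n'}\mid u(z')=x',\ l(z')\in U\}
$$
is non-empty. It is open in a fibre of $u$, hence smooth and geometrically irreducible. Therefore, $Z^\circ\times_UT$ is smooth and geometrically irreducible, so it has a $\kappa$-point. This is a chain $z\in Z_{n+n'}$ above $(x,x')$.

Since $l\colon Z_n\to M$ is smooth, the morphism $(l,u)\colon Z_n\to M\times M$ is smooth along $Z^\circ$. By base change, $Z_{n+n'}=Z_n\times_MZ_{n'}\to M\times Z_{n'}$ is smooth at $z$. Composing with the smooth morphism $\mathrm{id}\times u$ gives the claim.

Next, suppose that there are counterexamples over finite fields $\kappa_i$ whose cardinalities tend to infinity. We may assume that Frobenius always maps to the same $w\in W$. Let $\kappa_i'/\kappa_i$ be the extension whose degree is the order of $w$. A non-principal ultraproduct of these extensions is a cyclic extension $\kappa'/\kappa$ with group $\langle w\rangle$, and $\kappa$ is PAC by the Lang--Weil estimates \cite{Ax}. The counterexamples define points $x,x'\in M_\rho(\kappa)$ that satisfy our assumptions, so we obtain a chain of some length $n$ over $\kappa$.

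For fixed $n$, the existence of such a chain is a first-order statement about $\kappa'$, its automorphism, and the coordinates of $x$ and $x'$. By \L o\'s's theorem, it holds for infinitely many $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: isogeny}]
The markings of the smooth models of $S$ and $S'$ form two $W$-torsors over $O$. They are isomorphic over $\kappa$, and thus over the henselian ring $O$. We twist $M$ and the $Z_n$ by this torsor. The two models then define an $O$-point of $M\times M$.

By Proposition \ref{prop: rational chain}, for some $n$, the fibre of $Z_n$ over this point has a $\kappa$-point at which it is smooth over $O$. By Hensel's lemma, it has an $O$-point. Over $K$, we obtain surfaces $S=S_0,S_1,\dots,S_n=S'$, where consecutive surfaces are related as in Proposition \ref{prop: halphen} with $m=2$. Composing the maps $S_i\dashrightarrow S_{i-1}$ gives a separable map $S'\dashrightarrow S$ of degree $4^n$.
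\end{proof}

\section{Unirationality in positive characteristic}\label{sec: positive}

In this section, the characteristic is an odd prime $p$. We supply the one unirational surface of each type that the isogeny theorem requires.

\subsection{Moving torsors}
Subgroups of order $p$ of $\GG_a$ move in families, and by Proposition \ref{prop: halphen}, so do the associated torsors. Pushing rational curves from torsors to the Jacobian is an idea of Bogomolov and Tschinkel \cite{BT}. Zou \cite{Zou} used moving torsors of order $p$ to sweep out supersingular K3 surfaces. The proof that our curves move is the same in outline as his, including the use of the Lang--N\'eron theorem.

Let $\hh:=\Hom(\Lambda,\GG_a)$. By Hilbert's Theorem 90, every twist $\hh_\rho$ is a vector group of dimension $8$.

\begin{Lemma}\label{lem: cusp}
Let $k$ be perfect and let $\chi\in\hh_\rho(k)$ be regular. If $S:=S(\GG_a,\chi)$ is not isotrivial, then it is unirational over $k$.
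\end{Lemma}

\begin{proof}
Consider the group scheme
$$
\{(c,\chi')\in\GG_a\times\hh_\rho\mid\chi'(\lambda)^p-\chi'(\lambda)=c\,\chi(\lambda)\text{ for all }\lambda\in\Lambda\}.
$$
It is finite \'etale over the $c$-line. Its identity component is smooth, unipotent, and of dimension one, hence isomorphic to $\GG_a$. Let $L$ be its function field.

Over $L$, we apply Proposition \ref{prop: halphen} to $\chi'$, with $N=1$ and $\psi(y)=(y^p-y)/c$. We obtain a surface $H$ with Jacobian $J(S)_L$, and a map from $R\cong\PP^1_L$ to $J(S)_L$. This is a rational map $\PP^1\times\GG_a\dashrightarrow J(S)$ over $k$, and we claim that it is dominant.

If not, then its image is a geometrically integral curve $\Gamma$ that dominates $\PP^1$. Let $\Omega\supset\bar k$ be algebraically closed of uncountable transcendence degree. Set $Q:=\Omega(t)$ and let $\mathsf{E}$ be the generic fibre of $J(S)_\Omega$. Each of the uncountably many $k$-embeddings $\iota\colon L\to\Omega$ gives a surface $H_\iota$. Its generic fibre $T_\iota$ is an $\mathsf{E}$-torsor, and $R_\iota$ defines a point of $T_\iota$ whose residue field $Q_\iota$ has degree $p$ over $Q$ and contains $\Omega(\Gamma)$.

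\emph{Step 1: $Q_\iota$ is $\Omega(\Gamma)$ or $Q^{1/p}$.} Otherwise, $\Omega(\Gamma)=Q$ and $Q_\iota/Q$ is separable. Then, two distinct conjugates of our point have the same image under $y\mapsto\OO(py-R)$. Their difference is a point of order $p$ in $\mathsf{E}(Q^s)$. This forces $j(\mathsf{E})$ to be a $p$-th power, which is impossible since it has a simple pole.

\emph{Step 2: there are only finitely many $T_\iota$ up to isomorphism.} The torsors that split over a fixed finite Galois extension $Q'/Q$ are classified by $H^1(\Gal(Q'/Q),\mathsf{E}(Q'))$. This group is finite, since $\mathsf{E}(Q')$ is finitely generated by the Lang--N\'eron theorem.

Now, suppose that $T_\iota$ splits over $Q^{1/p}$, that is, its Frobenius twist $T_\iota^{(p)}$ has a $Q$-point. Let $U\subset\PP^1_\Omega$ be the dense open subset over which $J(S)$ is an ordinary elliptic curve $\mathcal{E}$. By Proposition \ref{prop: halphen}, the fibres of $H_\iota$ over $U$ are integral. Thus, $H_\iota|_U$ has sections \'etale locally and is an $\mathcal{E}$-torsor. The $Q$-point extends to a section of its Frobenius twist, so this torsor comes from $H^1_{\mathrm{fppf}}(U,\mathcal{E}[\mathrm{Fr}])$. This group is finite. Indeed, the Frobenius kernel $\mathcal{E}[\mathrm{Fr}]$ becomes $\mu_p$ over a finite \'etale cover $U'\to U$ of degree prime to $p$, and $\OO(U')^\times/p$ and $\Pic(U')[p]$ are finite.

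\emph{Step 3: conclusion.} The torsor $T_\iota$ determines its minimal model $H_\iota$ and the multiple fibre $pF$. It also determines the unique isomorphism $\Pic^0_F\cong\GG_a$ that sends $\OO_F(-F)$ to $1$. Hence, it determines a countable subgroup of $\Omega$, the image of $F^\perp\subset\Pic(H_\iota)$, which contains all values of $\chi'_\iota$. By Step 2, there are only countably many $\chi'_\iota$. But $\chi'_\iota$ determines $c$ and thus $\iota$, a contradiction.
\end{proof}

\subsection{One surface of each type}

\begin{Proposition}\label{prop: seed}
There is a constant $q_1\geq q_0$ with the following property. Let $\kappa$ be a field of odd characteristic with at least $q_1$ elements, and let $\rho\colon\Gal(\kappa^s/\kappa)\to W$. Then, there is a del Pezzo surface of degree one and type $\rho$ over $\kappa$ that is unirational and not isotrivial.
\end{Proposition}

\begin{proof}
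Let $\hh^\circ\subset\hh$ be the $W$-stable open subscheme, over $\ZZ[1/2]$, where $\chi$ is regular and $S(\GG_a,\chi)$ is not isotrivial. It is non-empty in every odd characteristic. Indeed, the surface
$$
y^2\,=\,x^3+s^2x^2+st^5+s^5t+cs^6
$$
in $\PP(1,1,2,3)$ is smooth for general $c$, because $x^3+x^2+t^5+t$ has finitely many critical points. Its anticanonical curve $s=0$ is cuspidal, and those with $t^5+s^4t+cs^5=0$ are nodal.

The complement of $\hh^\circ$ is cut out by finitely many polynomials over $\ZZ[1/2]$. Hence, in every odd characteristic, it lies in a hypersurface whose degree is bounded by an absolute constant. Since $\hh_\rho$ is a vector space, there is a point $\chi\in\hh^\circ_\rho(\kappa)$ as soon as $|\kappa|$ exceeds this bound.

By Lemma \ref{lem: cusp}, the surface $S(\GG_a,\chi)$ is unirational over $\kappa^{1/p^e}$ for some $e$. Applying the isomorphism $\kappa^{1/p^e}\to\kappa$, $a\mapsto a^{p^e}$, we see that $S(\GG_a,\chi^{p^e})$ is unirational over $\kappa$. It has type $\rho$ and is not isotrivial.
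\end{proof}

\subsection{Surfaces with good reduction}
Theorem \ref{thm: unirational} is the case $O=\FF_q[[t]]$ of the following result.

\begin{Theorem}\label{thm: unirational general}
Let $\kappa$ be a field of odd characteristic that is PAC, or finite with at least $q_1$ elements. Let $O$ be a henselian local $\kappa$-algebra with residue field $\kappa$, which is a domain with fraction field $K$. Then, every del Pezzo surface $S$ of degree one over $K$ with good reduction over $O$ is unirational over $K$.
\end{Theorem}

\begin{proof}
Let $\rho$ be the type of the reduction of $S$, and let $S_0$ be the surface over $\kappa$ given by Proposition \ref{prop: seed}. The constant surface $S':=S_0\times_\kappa K$ is unirational and has good reduction $S_0$. By Theorem \ref{thm: isogeny}, it dominates $S$.
\end{proof}

\section{Surfaces over $p$-adic fields}\label{sec: padic}

In this final section, we prove Theorem \ref{thm: padic}. Lemma \ref{lem: cusp} is not available in characteristic zero. For most types, it can be replaced by the following variant of the Jacobian construction of \cite{CLOP}, for which we claim no originality.

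\begin{Proposition}\label{prop: jacobian}
Let $K$ be a finite extension of $\QQ_p$ with $p$ odd, and let $S$ be a del Pezzo surface of degree one over $K$ with good reduction of type $w$. If $\det(1-w)\neq1$, then $S$ is unirational.
\end{Proposition}

\begin{proof}
The affine Weyl group $\Lambda\rtimes W$ acts on $\Pic(J(S)_{\bar K})=I_{1,9}$, where $\Lambda$ acts through the translations by sections. Its simple roots are $h-e_1-e_2-e_3$ and the $e_i-e_{i+1}$ for $1\leq i\leq8$.

Since $\det(1-w)$ is non-negative and different from $1$, the element $w$ fixes a non-zero point of $\Lambda_\RR/\Lambda$. Hence, some lift $\widetilde{w}\in\Lambda\rtimes W$ of $w$ fixes a point $v\in\Lambda_\RR\setminus\Lambda$. In particular, $\widetilde{w}$ has the same order as $w$. We may therefore twist the smooth model of $J(S)$ by the corresponding unramified cocycle of translations. This gives a $K$-form $H$ of $J(S)$ with good reduction, on whose geometric Picard group Frobenius acts as $\widetilde{w}$. Its Jacobian is $J(S)$, so it dominates $S$. The reduction of $H$ has a rational point by Weil's theorem \cite[Section 27]{Manin}, so $H(K)$ is Zariski dense.

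The stabiliser of a point of an alcove is generated by the reflections in the walls through that point. As $v\notin\Lambda$, a conjugate of $\widetilde{w}$ lies in the subgroup generated by all simple reflections but one, where the omitted root is not $e_8-e_9$. All fibres of $J(S)$ are irreducible, so every basis in the Weyl orbit of $h,e_1,\dots,e_9$ comes from a contraction to $\PP^2$. Depending on the omitted root, Frobenius preserves the following in such a basis:
$$
\begin{array}{|l|l|l|}\hline
\text{omitted root}&\text{preserved}&\text{structure on }H\\ \hline
h-e_1-e_2-e_3&\{e_1,\dots,e_9\}&\text{contraction to degree }9\\
e_1-e_2&h-e_1&\text{conic bundle}\\
e_2-e_3&\{h-e_1-e_2,e_3,\dots,e_9\}&\text{contraction to degree }8\\
e_i-e_{i+1},\ 3\leq i\leq7&\{e_{i+1},\dots,e_9\}&\text{contraction to degree }9-i\\ \hline
\end{array}
$$
Del Pezzo surfaces of degree at least $2$ with a dense set of rational points are unirational \cite[Section 29]{Manin}. So are geometrically rational conic bundles with a rational point over a $p$-adic field \cite{Yanchevskii, Kollar}. Hence, $H$ and $S$ are unirational.
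\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: padic}]
By Theorem \ref{thm: isogeny}, any two surfaces with good reduction of type $w$ dominate each other, which gives the dichotomy. The last assertion is Proposition \ref{prop: jacobian}. By Carter's tables \cite{Carter}, the classes with $\det(1-w)=1$ are the nine classes $E_8,E_8(a_1),\dots,E_8(a_8)$.
\end{proof}

\begin{thebibliography}{CLOP26}

\bibitem[Ax68]{Ax} J.~Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968), 239--271.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BT00]{BT} F.~Bogomolov, Yu.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000), 351--368.

\bibitem[Car72]{Carter} R.~W.~Carter, \emph{Conjugacy classes in the Weyl group}, Compositio Math. 25 (1972), 1--59.

\bibitem[Cas91]{Cassels} J.~W.~S.~Cassels, \emph{Lectures on elliptic curves}, Cambridge University Press, 1991.

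\bibitem[CD89]{CD} F.~Cossec, I.~Dolgachev, \emph{Enriques surfaces I}, Birkh\"auser, 1989.

\bibitem[CLOP26]{CLOP} I.~Cheltsov, K.~Loginov, D.~Orlov, Yu.~Prokhorov, \emph{Unirational del Pezzo surfaces of degree one}, arXiv:2608.15435.

\bibitem[Dem80]{Demazure} M.~Demazure, \emph{Surfaces de Del Pezzo I--V}, in: S\'eminaire sur les singularit\'es des surfaces, Lecture Notes in Math. 777, Springer, 1980.

\bibitem[KM17]{KM} J.~Koll\'ar, M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. 139 (2017), 915--936.

\bibitem[Kol99]{Kollar} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. 150 (1999), 357--367.

\bibitem[Man86]{Manin} Yu.~I.~Manin, \emph{Cubic forms}, second edition, North-Holland, 1986.

\bibitem[Mas26]{Massarenti} A.~Massarenti, \emph{Unirational Fano threefolds}, arXiv:2608.22333.

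\bibitem[M\'er82]{Merindol} J.-Y.~M\'erindol, \emph{Les singularit\'es simples elliptiques, leurs d\'eformations, les surfaces de Del Pezzo et les transformations quadratiques}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 17--44.

\bibitem[Ray70]{Raynaud} M.~Raynaud, \emph{Sp\'ecialisation du foncteur de Picard}, Publ. Math. IH\'ES 38 (1970), 27--76.

\bibitem[SS19]{SS} M.~Sch\"utt, T.~Shioda, \emph{Mordell--Weil lattices}, Springer, 2019.

\bibitem[STV14]{STVA} C.~Salgado, D.~Testa, A.~V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree 2}, J. London Math. Soc. 90 (2014), 121--139.

\bibitem[Yan92]{Yanchevskii} V.~I.~Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles over large arithmetic fields}, Ast\'erisque 209 (1992), 311--320.

\bibitem[Zou26]{Zou} H.~Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

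\end{thebibliography}

\end{document}
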